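# A monotone model of the polynomial connectedness locus in every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge2$ we construct a locally connected continuum $X_d$, defined in terms of laminations alone, and a continuous map from the degree $d$ connectedness locus onto $X_d$ all of whose fibers are connected. The fiber of a finitely renormalizable polynomial with only repelling cycles is a single point. Consequently the connectedness locus is locally connected at every such polynomial. This extends Yoccoz's theorem on the Mandelbrot set to all degrees.

## 1. Introduction

Let $\mathcal P_d\cong\mathbb C^{d-1}$ be the space of monic centered polynomials of degree $d$, and let $\mathcal C_d$ be the set of those with connected Julia set. A map is *monotone* if its fibers are connected.

### Previous results

Thurston [Th] constructed a locally connected combinatorial model onto which $\partial\mathcal C_2$ maps monotonically. Blokh, Oversteegen, Ptacek and Timorin [BOPT1] recovered it as a quotient of a space of laminations, with the long-term aim of modeling $\partial\mathcal C_d$ for all $d$. The problem of finding a monotone model in degree $d$ is posed again in [BOT]. One difficulty is that $\mathcal C_3$ is not locally connected [La]. Another is that combinatorial rigidity fails for cubics [He].

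Kiwi [K2] described the combinatorics of polynomials with only repelling cycles, and [BOPT2] models that part of the cubic locus. The best global result is due to Blokh, Oversteegen, Timorin and Wang [BOTW]. It treats $d=3$ and collapses each analogue of a maximal baby Mandelbrot set to a point. All its fibers are proved connected except the central one, for which the question is left open.

Call $f\in\mathcal C_d$ a *Yoccoz polynomial* if all its cycles are repelling and it is at most finitely renormalizable in the sense of [KvS]. Local connectivity of parameter space at such maps is due to Yoccoz for $d=2$ [Hu], and to [AKLS] within the unicritical families. For non-renormalizable cubics it can be deduced from [BOTW]. Wang [W] treats the bundle of quadratic filled Julia sets. Kozlovski and van Strien [KvS] proved rigidity in all degrees, but rigidity by itself does not provide connected neighborhoods in $\mathcal C_d$.

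### The model

Let $\mathbb T=\mathbb R/\mathbb Z$ and $\sigma(t)=dt$. The *period* of a rational angle is the period of the cycle in its forward orbit. A *chord* is a pair of distinct angles. Two chords *cross* if their endpoints are distinct and alternate. For $f\in\mathcal C_d$, let $\lambda(f)$ be the set of rational chords whose two external rays land together.

A *critical portrait* $\Theta$ is a collection of finite sets $\Theta_i\subset\mathbb T$, its *classes*, such that:

- each class has at least two points, its *vertices*, and $\sigma$ maps it to one point, its *value*;
- the convex hulls of the classes are pairwise disjoint;
- $\sum(\#\Theta_i-1)=d-1$.

The hulls cut the disk into $d$ regions, whose traces on $\mathbb T$ are the *sectors*. On each sector, $\sigma$ is injective, preserves cyclic order, and omits only values of $\Theta$. Let $\lambda(\Theta)$ be the set of rational chords $(s,t)$ such that $\sigma^js$ and $\sigma^jt$ lie in a common sector for every $j\ge0$. Let $\mathcal A_d$ be the space of critical portraits.

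Given $k\ge0$, $n\ge1$ and $u,w_0,w_1\in\mathbb Z^2$, put
$$x_\omega=(s_\omega,t_\omega)=d^{-k}\Big(u+\sum_{j\ge1}d^{-jn}w_{\omega_j}\Big)\in\mathbb T^2,\qquad\omega\in\{0,1\}^{\mathbb N}.$$
If $\omega\mapsto s_\omega$ and $\omega\mapsto t_\omega$ are injective with disjoint images, we call the Cantor set of chords $H=\{x_\omega\}$ a *horseshoe*. Let $\mathcal H(f)$ be the set of horseshoes all of whose rational chords of sufficiently large periods belong to $\lambda(f)$. Define $\mathcal H(\Theta)$ in the same way.

The model $X_d$ is the quotient of $\mathcal A_d$ obtained by identifying $\Theta$ and $\Theta'$ when $\mathcal H(\Theta)=\mathcal H(\Theta')$.

**Theorem A.** *Let $d\ge2$.*

1. *$X_d$ is a compact, connected, locally connected metrizable space.*
2. *For every $f\in\mathcal C_d$ there is a portrait $\Theta$ with $\mathcal H(\Theta)=\mathcal H(f)$. The map $\pi:\mathcal C_d\to X_d$, $\pi(f)=[\Theta]$, is continuous and onto.*
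3. *The map $\pi$ is monotone. Its restriction to $\partial\mathcal C_d$ is also monotone and onto.*
4. *If $f$ is a Yoccoz polynomial, then $\pi^{-1}(\pi(f))=\{f\}$.*

**Theorem B.** *For every $d\ge2$, both $\mathcal C_d$ and $\partial\mathcal C_d$ are locally connected at every Yoccoz polynomial.*

Yoccoz polynomials include all Misiurewicz polynomials. They also have full bifurcation measure, since almost every polynomial has only repelling cycles and has all critical orbits dense in its Julia set [DF]. By part 4, no baby Mandelbrot set is collapsed.

The model does collapse the closure of each hyperbolic component, as must every continuous map from $\mathcal C_d$ to a Hausdorff space that depends only on $\lambda(f)$. Thus for $d=2$ it is coarser than Thurston's model of the boundary. We do not claim that $X_d$ is the finest possible model.

### Method

The proof has two main steps. Section 4 uses a maximum principle to join every polynomial, within its fiber, to the boundary of the shift locus. This is in the spirit of Radó's theorem and of the description of the Shilov boundary in [DF]. Sections 5–7 then move any portrait, through its fiber, to a distinguished one. That step uses slices like those of [BH], a parity form of the classical wake argument, and a variant of Thurston's extremal-leaf argument. The choice of horseshoes is suggested by the continuity of core entropy [GT].

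## 2. Background

Let $G_f$ be the Green function of $f$, and let $G(f)$ be its maximum over the critical points. The function $G$ is continuous, plurisubharmonic and proper, with zero set $\mathcal C_d$ [BH, DF]. The Böttcher coordinate $\phi_f$ is defined on $\{G_f>G(f)\}$ and is holomorphic in $(f,z)$.

An external ray either ends at a critical or precritical point, or is *smooth*. A rational angle $s$ is *stable* for $f$ if its ray is smooth and the orbit of its landing point $z_s(f)$ contains no critical or parabolic point.

We use the following known results.

**Fact 1** ([GM, Mi]). Smooth rational rays land, and periodic ones land at repelling or parabolic points. Rays landing on one cycle have the same period. If $f\in\mathcal C_d$, a parabolic point of period $k$ whose multiplier has order $q$ is the landing point of a ray of period $kq$.

Stability of $s$ is an open condition on $f$. Where it holds, the closed ray moves continuously and $z_s$ is holomorphic. Where $s$ and $t$ are both stable, the truth of $z_s=z_t$ is locally constant.

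**Fact 2** ([Go, K1, K2]). The space $\mathcal A_d$ is a metrizable continuum. It is a quotient of the polyhedron of loop-free collections of $d-1$ non-crossing critical chords, obtained by merging chords that touch. Hence it is locally connected. The conditions "$s,t$ lie in one sector" and "$s,t$ lie in different sectors" are open in $(\Theta,s,t)$. Portraits consisting of $d-1$ chords with distinct values are dense.

For $r>0$ there is a unique $P(\Theta,r)\in\mathcal P_d$ whose critical points all have potential $r$ and are the endpoints of the rays in the respective classes of $\Theta$. The map $P$ is a homeomorphism onto the set of polynomials whose critical points have a common positive potential. Rational angles whose orbits avoid the vertices are stable for $P(\Theta,r)$. Two such rays land together exactly when they form a chord of $\lambda(\Theta)$.

The *impression* $I(\Theta)$ is the set of limits of $P(\Theta_j,r_j)$ as $\Theta_j\to\Theta$ and $r_j\to0$. It is a continuum in $\partial\mathcal C_d$, and it depends upper semicontinuously on $\Theta$.

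**Fact 3** ([BFH, K2]). Suppose all vertices of $\Theta$ are strictly preperiodic. Then there is exactly one $f\in\mathcal C_d$ for which the rays of each class land together. Moreover $I(\Theta)=\{f\}$ and $\lambda(\Theta)\subset\lambda(f)$.

**Fact 4.** Let $f$ be a Yoccoz polynomial.

- (a) Its Julia set is a dendrite. There is a finite union $Z$ of cycles, with at least two rays landing at each point, whose puzzle pieces shrink to points. Hence any two points of the Julia set are separated by a pair of rays landing at an iterated preimage of $Z$ [KvS, Theorem 1.1 and §2].
- (b) If the rays of each class of $\Theta$ land together, then $I(\Theta)=\{f\}$. Indeed, by [K2, §4 and Theorem 1], every $g\in I(\Theta)$ has only repelling cycles and $\lambda(g)=\lambda(f)$. Rigidity and the absence of invariant line fields [KvS, Theorems 1.1 and 1.2] then give $g=f$.

**Exceptional periods.** For $f\in\mathcal C_d$, let $E(f)$ be the set of periods of unstable rational angles. Each such period belongs to a parabolic cycle or to a repelling cycle hit by a critical orbit, so $\#E(f)\le d-1$. Let $E(\Theta)$ be the set of periods of rational vertices. Again $\#E(\Theta)\le d-1$.

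A rational chord is *regular* for $f$, or for $\Theta$, if neither endpoint has an exceptional period. Two sets of chords *agree outside* $E$ if they contain the same rational chords with both periods outside $E$. Facts 1 and 2 give:

**(2.1)** Membership of a regular chord in $\lambda(f)$, or in $\lambda(\Theta)$, is unchanged by small perturbations of $f$, or of $\Theta$.

**(2.2)** If $g\in I(\Theta)$, then $\lambda(g)$ and $\lambda(\Theta)$ agree outside $E(g)\cup E(\Theta)$.

We also need the following standard consequence of $\sigma$ being injective and order preserving on sectors.

**(2.3)** The endpoints of a chord of $\lambda(\Theta)$ have equal periods and preperiods. Chords of $\lambda(\Theta)$ with different periods are disjoint, since chords that meet follow the same sequence of sectors.

## 3. The space $X_d$

A *cylinder* of a horseshoe is obtained by fixing an initial word of $\omega$. It is again a horseshoe. So is the subset obtained by restricting $\omega$ to concatenations of two distinct words of equal length.

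The maps $\omega\mapsto\sigma^is_\omega$ and $\omega\mapsto\sigma^it_\omega$ are finite-to-one, and $\sigma^n$ acts on the pairs $\sigma^kx_\omega$ by shifting $\omega$. Taking $\omega$ eventually periodic, we see that every cylinder contains rational chords of arbitrarily large periods.

Say that a chord *crosses* $\Theta$ if it crosses a chord joining two vertices of one class.

**Lemma 3.1.** *A horseshoe $H$ belongs to $\mathcal H(\Theta)$ if and only if no chord in its forward orbit crosses $\Theta$. In that case every regular chord of $H$ is in $\lambda(\Theta)$.*

*Proof.* A regular chord is in $\lambda(\Theta)$ exactly when its orbit does not cross $\Theta$. If some $\sigma^jx_\omega$ crosses $\Theta$, the same holds on a whole cylinder. That cylinder contains rational chords of arbitrarily large periods. ∎

**Proof of Theorem A(1).** By Fact 2, it suffices to show that the equivalence relation is closed. Suppose $H\in\mathcal H(\Theta)\setminus\mathcal H(\Theta')$. Some chord of $H$ has an iterate whose endpoints lie in different sectors of $\Theta'$. After replacing $H$ by a cylinder, this holds for all chords of $H$ and all portraits near $\Theta'$.

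For even $m$, let $H_m\subset H$ be the horseshoe generated by the words $0^m10^{m+1}1$ and $0^{m+1}10^m1$. Let $\Sigma_m$ be the compact set of all shifts of its sequences. The sets $\Sigma_m$ are pairwise disjoint. The forward orbit of $H_m$ lies in the compact set
$$\{\sigma^ix_\omega:\omega\in\Sigma_m,\ 0\le i<k+n\}.$$
Only finitely many $\omega$ give a vertex of $\Theta$ in this way. So for large $m$ this compact set avoids the vertices, and each of its pairs lies in one sector of $\Theta$. The latter property persists near $\Theta$.

Hence $H_m$ distinguishes every portrait near $\Theta$ from every portrait near $\Theta'$. ∎

## 4. The map $\pi$

**Proposition 4.1.** *Let $f\in\mathcal C_d$ and $p\in\mathcal P_d$. There is a continuum $C\subset\mathcal C_d$ containing $f$ such that:*

1. *for each $g\in C$, the sets $\lambda(f)$ and $\lambda(g)$ agree outside $E(f)\cup E(g)$;*
2. *some $g\in C$ lies in an impression and satisfies $\|g-p\|\ge\|f-p\|$.*

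*Proof.* Exhaust the rational angles with period outside $E(f)$ by finite forward invariant sets $Q_1\subset Q_2\subset\cdots$. Let $\Omega_j$ be the component containing $f$ of the open set where $G<1/j$ and all angles of $Q_j$ are stable. Put $C=\bigcap\overline{\Omega_j}$. This is a continuum in $\mathcal C_d$, and property 1 follows from Fact 1.

The union of the impressions is closed. So it suffices to find, for each $j$, a point $g_j\in\Omega_j$ in an impression with $\|g_j-p\|^2\ge\|f-p\|^2-1/j$.

*Step 1: a barrier.* Let $\mathrm{Par}_n$ be the set of polynomials having a point of exact period $k$ whose multiplier has order $q$, for some $kq=n$. This set is constructible.

It is also closed. Suppose points of type $(k,q)$ converge to a point of period $k'$. If $k'=k$, the limit has type $(k,q)$. Otherwise, by the standard description of colliding periodic points, the multiplier of the limit has order $k/k'$, and so $q=1$. In both cases the limit polynomial is in $\mathrm{Par}_n$.

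Thus $\mathrm{Par}_n$ is algebraic. By Fact 1 it does not contain $f$ when $n\notin E(f)$. Choose a polynomial function $R$ with $R(f)\ne0$ that vanishes on $\mathrm{Par}_n$ for every period $n$ occurring in $Q_j$. Define
$$\Delta(g)=R(g)\prod_{s\in Q_j}g'(z_s(g)).$$
This is a bounded holomorphic function on $\Omega_j$, and $\Delta(f)\ne0$.

We claim that $\Delta$ tends to $0$ at every $g\in\mathcal C_d\cap\partial\Omega_j$. Some angle of $Q_j$ is unstable for such a $g$. If a periodic one is, then $R(g)=0$. Otherwise there is an unstable $s\in Q_j$ with $\sigma s$ stable, so $z_s(g)$ is a critical point. The closed ray of angle $\sigma s$ moves continuously near $g$. Lifting it shows that $z_s(h)\to z_s(g)$ as $h\to g$ in $\Omega_j$. This proves the claim.

It follows that, for $\varepsilon>0$, the function
$$u(g)=\varepsilon\log|\Delta(g)|+\|g-p\|^2$$
attains its maximum on $\mathcal C_d\cap\Omega_j$ at a point $g_j$ with $\Delta(g_j)\ne0$. For small $\varepsilon$, the inequality $u(g_j)\ge u(f)$ gives the required distance bound.

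*Step 2: $g_j$ lies in an impression.* Take a closed ball $B\subset\Omega_j$ centered at $g_j$ on which $\Delta\ne0$. The function $v(g)=u(g)-\frac12\|g-g_j\|^2$ is strictly plurisubharmonic, and its only maximum on $B\cap\mathcal C_d$ is at $g_j$. Let $h_r$ maximize $v$ on $B\cap\{G\le r\}$. Then $h_r\to g_j$ as $r\to0$.

Suppose $h_r$ is interior to $B$ and has a critical point of potential less than $r$. Pass to the space of polynomials with marked critical points, a finite branched cover isomorphic to $\mathbb C^{d-1}$. For each marked point $c_i$ of potential $r$, require $\phi_g(g(c_i))$ to remain constant.

These are at most $d-2$ holomorphic equations. Their solution set therefore contains a nonconstant holomorphic disk through $h_r$. Near the center of this disk $G\le r$, so $v$ has a local maximum on the disk. This contradicts strict plurisubharmonicity.

Hence $h_r=P(\Theta_r,r)$ for small $r$. Passing to a convergent sequence of portraits $\Theta_r$ shows that $g_j$ lies in an impression. ∎

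**Proof of Theorem A(2).** By Proposition 4.1 and (2.2), each $f$ has a portrait $\Theta$ such that $\lambda(f)$ and $\lambda(\Theta)$ agree outside at most $3(d-1)$ periods. Then $\mathcal H(f)=\mathcal H(\Theta)$. Also $\pi(I(\Theta))=[\Theta]$ by (2.2), so $\pi(\partial\mathcal C_d)=X_d$.

For continuity, let $f_j\to f$, and choose such portraits $\Theta_j$, with exceptional sets $E_j$. Pass to a subsequence on which $\Theta_j\to\Theta$ and the indicator functions of $E_j$ converge pointwise. The limit set $E$ has at most $3(d-1)$ elements. By (2.1), $\lambda(f)$ and $\lambda(\Theta)$ agree outside $E\cup E(f)\cup E(\Theta)$. Hence $\pi(f)=[\Theta]=\lim\pi(f_j)$. ∎

## 5. Changing one critical chord

Write $\pi=\rho\circ y$ for the monotone–light factorization. Thus $y:\mathcal C_d\to Y$ collapses each component of each fiber of $\pi$, the space $Y$ is compact and metrizable, and $\rho$ has totally disconnected fibers.

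The map $y$ is constant on each impression. Denote this constant by $y(\Theta)$. The map $\Theta\mapsto y(\Theta)$ is continuous, and it is onto by Proposition 4.1. So $\pi$ is monotone once we prove
$$\mathcal H(\Theta)=\mathcal H(\Theta')\quad\Longrightarrow\quad y(\Theta)=y(\Theta').\tag{5.1}$$

This section gives two ways to change a portrait discontinuously without changing $y$.

A *frame* $\Xi$ consists of $d-2$ disjoint critical chords with distinct irrational values. Exactly one complementary region has circular length $2/d$. Call it $S$. After the ends of each of its bounding chords are identified, $S$ double covers $\mathbb T$.

For $\theta\in\mathbb T$, add to $\Xi$ a critical chord $\ell(\theta)$ in $\overline S$ with value $\theta$, merging chords that touch. This gives a loop of portraits $\Psi(\theta)$. It consists of all portraits in which each chord of $\Xi$ lies in a class. Since $\ell(\theta)$ is a diameter of the double cover, we have:

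**(5.2)** A chord in $S$ with image $(a,b)$ crosses $\ell(\theta)$ exactly for $\theta$ in one of the two open arcs bounded by $a$ and $b$. Consequently, membership of a rational chord $m$ in $\lambda(\Psi(\theta))$ is the same for two values of $\theta$ that are neither endpoints of, nor separated by, any chord $\sigma^jm$ with $j\ge1$.

**Lemma 5.1.** *If $s,t$ are strictly preperiodic and $(s,t)\in\lambda(\Psi(s))$, then $y(\Psi(s))=y(\Psi(t))$.*

*Proof.* The hypothesis is open in $\Xi$, and the conclusion is closed. So we may perturb $\Xi$ to make its values strictly preperiodic, with periods different from one another and from that of $s$.

Let $I(\Psi(s))=\{f\}$, as in Fact 3. The rays of $\ell(s)$ land at a critical point $c$, and the rays $s,t$ land at $f(c)$. The rays of $\Xi$ land in pairs at the other critical points and cut the plane into regions. The map $f$ has degree two on the region corresponding to $S$, so $c$ is the only preimage of $f(c)$ in its closure. Both rays of $\ell(t)$ therefore land at $c$. By Fact 3, $I(\Psi(t))=\{f\}$. ∎

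Now let $b$ be a chord whose endpoints are periodic of period $n$. Call $s$ a *switch* if $b\in\lambda(\Psi(\theta))$ for $\theta$ immediately on one side of $s$ but not on the other. Every switch is an endpoint of a chord in the orbit of $b$.

**Lemma 5.2.** *For every switch $s$ there is a switch $s'\ne s$ such that $y(\Psi(s))=y(\Psi(s'))$, and $\lambda(\Psi(s))$ and $\lambda(\Psi(s'))$ agree outside $\{n\}$.*

*Proof.* Fix $r>0$. Let $D$ be the compact set of $g$ with $G(g)\le r$ for which the two rays of each chord of $\Xi$ end at a common critical point of potential $r$. These critical points $c_1,\dots,c_{d-2}$ are distinct. Let $c$ be the remaining one. Put $\Phi(g)=\phi_g(g(c))$ when $G_g(c)>r/d$. By Fact 2, the set
$$\partial D:=\{g\in D:G_g(c)=r\}$$
is the circle $\{P(\Psi(\theta),r)\}$, and $\Phi$ maps it bijectively onto $\{|w|=e^{dr}\}$.

*Step 1: $D$ is a surface after normalization.* The set $D\setminus\partial D$ is locally defined by fixing the $d-2$ numbers $\phi_g(g(c_i))$. So it is an analytic set whose irreducible components have positive dimension. None of them is compact, so each meets the collar $\{r/d<G_g(c)<r\}$.

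The map $\Phi$ sends this collar properly to an annulus. Its fibers are compact analytic sets, hence finite. Thus $D\setminus\partial D$ is a curve, and $\Phi$ is a branched covering on the collar.

To find its degree, consider a point of $\partial D$ with distinct critical values. Near it, the Böttcher coordinates of the critical values define a holomorphic map to $\mathbb C^{d-1}$. By Fact 2, this map is one-to-one over the real torus $\{|w_i|=e^{dr}\}$. It is therefore locally a finite branched covering. No open piece of that torus lies in a proper analytic set, so its local degree is one.

Since $\Phi$ is proper and injective on $\partial D$, it follows that $\Phi$ has degree one on the collar. Normalizing the interior turns $D$ into a compact surface with the single boundary circle $\partial D$. We work on this surface.

*Step 2: unstable parameters.* Let $K\subset D$ be the compact set where an endpoint of $b$ is unstable. We claim that, for $g\in K$, all rational angles of period other than $n$ are stable.

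No rational ray ends at a point $c_i$, because the values of $\Xi$ are irrational. Suppose some rational ray is not smooth. Then one of its iterates ends at $c$. The point $g(c)$ is neither critical nor precritical, so only one ray passes through it. Hence all non-smooth rational rays have the same period. All critical points escape, so all smooth rational rays are stable. The common period must therefore be $n$.

If all rational rays are smooth, a ray of $b$ lands on a parabolic cycle, which attracts $c$. There is then no other parabolic cycle and no critical point in the Julia set. The claim follows from Fact 1.

*Step 3: parity.* On $D\setminus K$, let $\chi$ be the locally constant function recording whether the rays of $b$ land together. The set $K\cap\partial D$ is finite. Along $\partial D$, the function $\chi$ changes exactly at the switches.

Suppose the component of $K$ containing $P(\Psi(s),r)$ contains no other switch. Then $K=K_0\sqcup K_1$ with both sets closed, where $K_0$ contains this switch and no other. Choose a compact subsurface that is a relative neighborhood of $K_0$ and misses $K_1$. Its boundary is a finite union of circles along which $\chi$ changes exactly once. This is impossible.

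So a continuum $C_r\subset K$ joins $P(\Psi(s),r)$ to $P(\Psi(s'),r)$ for another switch $s'$. By Step 2, the landing pattern outside period $n$ is constant on $C_r$. This proves the assertion about laminations.

Finally let $r\to0$ along a sequence for which $s'$ is fixed and $C_r$ converges in $\mathcal P_d$. The limit is a continuum meeting $I(\Psi(s))$ and $I(\Psi(s'))$. For each $g$ in it, $\lambda(g)$ and $\lambda(\Psi(s))$ agree outside $E(g)\cup\{n\}$. So this continuum lies in one fiber of $\pi$. ∎

## 6. The structure of an equivalence class

Fix $\xi\in X_d$ and a portrait $\Theta\in\xi$. Write $\mathcal H=\mathcal H(\Theta)$, and let $L$ be the set of all chords of all horseshoes in $\mathcal H$.

**Lemma 6.1.** *No two chords of $L$ cross. If $m\in L$ is regular for $\Theta$, then $\sigma m\in L$, and the pullback of $m$ in each sector of $\Theta$ is in $L$.*

*Proof.* Two crossing chords could be perturbed within their horseshoes to crossing regular chords of different periods. This contradicts (2.3). For the other assertions, take the image or pullback of a small cylinder containing $m$. It is a horseshoe, and it is in $\mathcal H$ by Lemma 3.1. ∎

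### Blocks and base points

Write $a\asymp b$ if no chord of $L$ crosses $(a,b)$. By perturbing within horseshoes, it suffices to test regular chords whose endpoints avoid any given finite set. It follows that $\asymp$ is a closed equivalence relation whose classes have disjoint convex hulls.

Call these classes *blocks*. They depend only on $\xi$. Every class of $\Theta$ lies in a block. Call a block *critical* if $\sigma$ is not injective on it, or equivalently if it contains a class of $\Theta$.

**Lemma 6.2.** *The map $\sigma$ sends blocks onto blocks. In a cycle of blocks containing a critical block, one can choose points $\beta(A)\in A$ with $\sigma\beta(A)=\beta(\sigma A)$.*

*Proof.* Let $T$ be a sector of $\Theta$. A regular chord of $L$ separating two points of $\overline T$ lies in $T$. Lemma 6.1 therefore gives
$$a\asymp b\iff\sigma a\asymp\sigma b\qquad(a,b\in\overline T).\tag{6.1}$$
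For arbitrary $a,b$ in a block $A$, every class of $\Theta$ whose hull meets the chord $(a,b)$ lies in $A$. Applying (6.1) in the successive sectors along this chord gives $\sigma a\asymp\sigma b$. By (6.1) again, if $A$ meets $\overline T$, then $A\cap\overline T$ maps onto an entire block. This proves the first assertion.

The blocks of a cycle containing a critical block are infinite, since each maps onto the next and not all do so injectively. Let $(a,b)$ be a complementary arc of such a block $A$. Its chord does not cross $\Theta$, so $a,b$ lie in the closure of one sector. By (6.1), either $\sigma a=\sigma b$, or $(\sigma a,\sigma b)$ is a complementary arc of $\sigma A$.

Extend $\sigma|_A$ linearly over the complementary arcs. This gives a locally nondecreasing circle map that collapses only finitely many of them. If $A$ is critical, it meets the closures of two sectors, so infinitely many points have at least two preimages. The degree is then at least two.

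The composition around the cycle thus has degree at least two, and so has a fixed point. If that point lies in a complementary arc, the arc maps onto itself and its endpoints are fixed. In either case there is a fixed point in $A$. Its orbit gives the points $\beta$. ∎

Let $\mathcal V$ be the finite set of blocks that are images of critical blocks or belong to a cycle containing a critical block. Choose a *base point* $\beta(V)\in V$ for each $V\in\mathcal V$, using Lemma 6.2 on the cycles. Make this choice once for $\xi$.

There is at most one portrait $\Theta^*$ whose classes lie in blocks and whose values are base points. Indeed, its classes lie in the sets $A\cap\sigma^{-1}(\beta(\sigma A))$ with $A$ critical. These sets have disjoint hulls, so their total multiplicity $\sum(\#-1)$ is at most $d-1$. The classes must therefore be exactly those sets that have more than one point.

We will show that $\Theta^*$ exists and that $y(\Theta)=y(\Theta^*)$. This implies (5.1).

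### A test for membership in $\xi$

A *bad orbit* is the orbit of a periodic chord such that:

- its endpoints have a common period, which is neither in $E(\Theta)$ nor the period of a base point;
- its chords do not cross one another, and each lies in a block;
- its chords are not in $\lambda(\Theta)$.

Some chord of a bad orbit crosses $\Theta$. Hence the blocks of a bad orbit form a cycle containing a critical block, and they all have base points.

**Lemma 6.3.** *There is a possibly empty sequence of bad orbits $O_1,O_2,\dots$ of pairwise distinct periods with the following property. If no chord of $L$ crosses a portrait $\Theta'$, and no $O_i$ is contained in $\lambda(\Theta')$, then $\Theta'\in\xi$.*

*Proof.* Let $\Theta'$ be crossed by no chord of $L$. Lemma 6.1 gives $\mathcal H\subset\mathcal H(\Theta')$.

Suppose $m=(s,t)\in\lambda(\Theta')$ is regular for both portraits and $\sigma m\in L$. Then $m\in L$. Indeed, $L$ contains a pullback $(s,t')$ of $\sigma m$, and this pullback is in $\lambda(\Theta')$. Thus $t$ and $t'$ lie in one sector of $\Theta'$ and have the same image, so $t=t'$.

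Now suppose $H=\{x_\omega\}\in\mathcal H(\Theta')\setminus\mathcal H$. Choose $m\in H\setminus\lambda(\Theta)$ regular for both portraits. Then $m\notin L$, so $\sigma^km\notin L$ by the preceding paragraph. The image under $\sigma^k$ of a small cylinder around $m$ is therefore a horseshoe outside $\mathcal H$.

By Lemma 3.1, there are $j\ge k$ and a cylinder on which $\sigma^jx_\omega$ crosses $\Theta$. Periodic sequences in this cylinder give periodic chords $\sigma^jx_\omega\notin\lambda(\Theta)$ of arbitrarily large period. For large periods, Lemma 6.1 applied to $\Theta'$ shows that their orbits cross neither themselves nor $L$. So these orbits are bad.

There are countably many horseshoes. We can therefore choose bad orbits $O_i$ of distinct periods so that infinitely many come from each $H$ that arises above for some $\Theta'$. If $\Theta'$ as in the statement had such an $H$, then infinitely many $O_i$ would lie in $\lambda(\Theta')$, a contradiction. ∎

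## 7. Connectedness of the fibers

### Finite approximation

Fix $N$ and consider only the orbits $O_i$ with $i\le N$. Let $\mathcal O$ be the set of their endpoints. Let $F$ be the finite set consisting of $\mathcal O$, the vertices and values of $\Theta$, the base points, and the preimages of the base points under $\sigma$.

**Lemma 7.1.** *There is a finite forward invariant set $M\subset L$ of rational chords such that:*

1. *each chord of $M$ is itself a block, and its period exceeds those of all rational points of $F$;*
2. *$M$ is $1/N$-dense in $L$, and separates any two points of $F$ in different blocks;*
3. *every complementary region of $M$ that meets $F$ is bounded only by strictly preperiodic chords.*

*Proof.* Call a chord $x_\omega$ of a horseshoe in $\mathcal H$ *good* if $\omega$ is eventually periodic but not eventually constant, and its periods exceed those in $F$. Good chords are dense in $L$, and their images are good.

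Changing a far digit of $\omega$ from $0$ to $1$, or from $1$ to $0$, moves $s_\omega$ in opposite directions. So a good chord is approximated on both sides by disjoint good chords whose orbits eventually merge with its own. In particular it is a block. All but finitely many of the approximating chords are strictly preperiodic.

Choose a finite forward invariant set of good chords satisfying property 2. On each side of each periodic chord in it, add a strictly preperiodic approximating chord, so close that no point of $F$ lies between them. Add the forward orbits of the new chords. This introduces no new periodic chord. ∎

For a block $A$ meeting $F$, let $W(A)$ be the trace on $\mathbb T$ of the complementary region of $M$ containing $A$. Distinct such blocks give disjoint sets $W(A)$. Let $M'$ be the set of pullbacks of $M$ in the sectors of $\Theta$. Then $M\subset M'\subset L\cap\lambda(\Theta)$.

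The *marks* are the endpoints of $M$, the points of $\mathcal O$, and the base points. A *state* is a portrait $\Psi$ consisting of $d-1$ chords with distinct irrational unmarked values, such that:

- $M'\subset\lambda(\Psi)$;
- no $O_i$ with $i\le N$ is contained in $\lambda(\Psi)$;
- each value lies in $W(V)$ for some $V\in\mathcal V$.

By Fact 2 and (2.1), there are states arbitrarily close to $\Theta$. Let $\mathcal S_N$ be the closure of the set of states.

**Proposition 7.2.** *The portrait $\Theta^*$ exists. For every state $\Psi$, a continuum in $y(\mathcal S_N)$ joins $y(\Psi)$ to $y(\Theta^*)$.*

*Proof.* We move each value in $W(V)$ in the positive direction toward $\beta(V)$. Values are moved by rotating their chords. The chords remain disjoint as long as the values remain distinct. The three listed conditions can change only at marks.

An *occupied arc* is a component of the complement of the marks that contains a value. It lies in some $W(V)$. It is *finished* if its right endpoint is $\beta(V)$.

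Let $\alpha$ be an unfinished occupied arc, with right endpoint $s$. Then $s$ is an endpoint of $M$, or $s\in\mathcal O\cap V$. To *push* $\alpha$ means to move all its values, keeping their order, so that they reach $s$ simultaneously and then pass slightly beyond it. This is a path in $\mathcal A_d$.

If a chord $(a,b)$ of some $O_i$ lies in a block $A$, call the positive arc $J=[a,b]$ *inner* when $\beta(A)\notin J$. Each such chord bounds exactly one inner arc. Put
$$\nu(J)=\#(J\cap A\cap\mathcal O).$$

There are three moves.

*Move 1: $s$ is an endpoint of $m=(s,t)\in M$.* The chord $m$ is strictly preperiodic, and $[s,t]$ misses $W(V)$. Move the last value in $\alpha$ to $s$, using the other chords as a frame. The orbit of $m$ avoids $\ell(s)$, whose endpoints have larger preperiod. So $m\in\lambda(\Psi(s))$.

By Lemma 5.1, we may jump to $\Psi(t)$ without changing $y$. Then move slightly beyond $t$. No chord of $M$ or of an $O_i$ separates the new value from the old one. By (5.2), the result is a state.

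*Move 2: $s$ is an endpoint of $O_i$, and pushing $\alpha$ does not put $O_i$ in the lamination.* Push $\alpha$. The other orbits and $M'$ have different periods from $s$, so they are unaffected. The result is a state.

*Move 3: $s$ is an endpoint of $O_i$, and $O_i$ has an inner arc $[s,t]$.* Move only the last value in $\alpha$, using the other chords as a frame. If it can pass $s$ without creating $O_i$, let it do so.

Otherwise $s$ is a switch for $(s,t)$. The periodic preimage of $s$ must be an endpoint of $\ell(s)$, so the periodic preimage of $(s,t)$ lies in $S$. It is not crossed by $\ell(\theta)$ for $\theta$ just beyond $s$. By (5.2), it is crossed for all $\theta\in(t,s)$. Hence the switch $s'$ supplied by Lemma 5.2 lies in $(s,t]$.

Jump to $\Psi(s')$. This preserves $y$, the presence of $M'$, and the absence of the other orbits. Since $M'$ is present at both switches, (5.2) shows that no chord of $M$ separates $s$ from $s'$. Thus $s'\in W(V)$. Move slightly to the side of $s'$ on which $O_i$ is absent. The result is a state.

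Each move carries a value past a mark, and no value passes its base point. So the moves cannot continue forever.

**Claim.** *If some occupied arc is unfinished, a move is available.*

Suppose not. Then every unfinished occupied arc $\alpha$ ends at an endpoint $s$ of some orbit $O_i$, and pushing $\alpha$ creates $O_i$. Moreover $O_i$ has no inner arc starting at $s$, so it has an inner arc $J_\alpha$ ending at $s$.

Different arcs correspond to different orbits. Indeed, some chord of $\Psi$ crosses $O_i$, and any push that creates $O_i$ must move that chord. Pushing two arcs creates both their orbits, since the periods differ. By (2.3), the chords of one orbit are disjoint from those of the other.

Choose $\alpha$ with $\nu(J_\alpha)$ minimal. Let $s$ and $O_i$ be its endpoint and orbit, let $n$ be the period of $s$, and let $\Psi^+$ be the result of pushing $\alpha$, with irrational values. Let $J=[a,b]$ be any inner arc of $O_i$, with block $A$, such that $\nu(J)\le\nu(J_\alpha)$.

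*(i) The set $J\cap W(A)$ contains no value of $\Psi^+$.*

Suppose it contains a pushed value. Then $A$ is the block of $s$. Since $J$ does not start at $s$, the point $s$ is interior to $J$. The chords of $O_i$ do not cross, so $J\supsetneq J_\alpha$. This gives $\nu(J)>\nu(J_\alpha)$, a contradiction.

Suppose it contains a value from another occupied arc $\alpha'$. Then $\alpha'\subset J$, so $\alpha'$ is unfinished. The chord of $J_{\alpha'}$ lies in $A$, has an endpoint in $J$, and is disjoint from $(a,b)$. Thus $J_{\alpha'}$ is interior to $J$. This gives $\nu(J_{\alpha'})<\nu(J_\alpha)$, again a contradiction.

*(ii) Pulling back.* Let $a',b'$ be the periodic preimages of $a,b$. They lie in a block $A'$ and in a sector $T$ of $\Psi^+$. Put $J'=[a',b']$. We show that $A'\cap J'\subset\overline T$.

Otherwise some $x\in A'\cap J'$ is cut off from $T$ by a critical chord $\ell$ bounding $T$, with both endpoints in $J'$. The value of $\ell$ lies in $J$, so by (i) it lies outside $W(A)$. Some chord of $M$ separates this value from $a$. The pullback of that chord in $T$ belongs to $M'$, because $M'\subset\lambda(\Psi^+)$. It separates $x$ from $a'$, contradicting $x\asymp a'$.

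Thus $\sigma$ maps $A'\cap J'$ nondecreasingly into $A\cap J$. Since $\sigma\beta(A')=\beta(A)$, the arc $J'$ is inner. Since $\sigma$ is injective on $\mathcal O$, we have $\nu(J')\le\nu(J)$.

*(iii) The contradiction.* Starting from $J_\alpha$, repeat (i) and (ii) around the whole cycle. For each resulting pair $(A,J)$, the map $\sigma^n$ sends $A\cap J$ nondecreasingly into itself. Every iterate of $A\cap J$ lies in the closure of a sector of $\Psi^+$.

Since $O_i$ is bad, one of its chords crosses $\Theta$. The corresponding set $A\cap J$ contains a vertex $x$ of $\Theta$. The $\sigma^n$-orbit of $x$ is monotone in $J$, so it converges to a fixed point of $\sigma^n$. That point is repelling, so the orbit is eventually constant.

Hence $x$ is rational, and its orbit avoids the irrational vertices of $\Psi^+$. It follows the same sectors as the endpoints of $J$. By (2.3), it has period $n$. This contradicts $n\notin E(\Theta)$ and proves the claim.

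After finitely many moves, all occupied arcs are therefore finished. Move all values to their base points. The vertices of the resulting portrait lie in $F$, and no class is separated by $M$. So its classes lie in blocks, and it is $\Theta^*$. Every path used lies in $\mathcal S_N$, and every jump preserves $y$. ∎

### Proof of Theorem A(3)

Choose a state $\Psi_N$ at each level $N$ so that $\Psi_N\to\Theta$. Proposition 7.2 gives continua in $y(\mathcal S_N)$ joining $y(\Psi_N)$ to $y(\Theta^*)$. A subsequence converges to a continuum $\Gamma$ containing $y(\Theta)$ and $y(\Theta^*)$.

Each point of $\Gamma$ has the form $y(\Theta')$, where $\Theta'$ is a limit of states whose levels tend to infinity. No chord of $L$ crosses $\Theta'$, because the sets $M$ become dense in $L$. No $O_i$ lies in $\lambda(\Theta')$, because that would be an open condition. Lemma 6.3 gives $\Theta'\in\xi$.

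Thus $\Gamma$ lies in the totally disconnected set $\rho^{-1}(\xi)$ and is a point. This proves (5.1), so $\pi$ is monotone.

For the boundary statement, let $U$ be a component of the interior of $\mathcal C_d$. The parameters in $U$ where a given rational angle is unstable satisfy a parabolic or critical orbit relation of bounded length. They lie in a proper algebraic set, which does not disconnect $U$. By Fact 1, any $f,g\in U$ have laminations agreeing outside $E(f)\cup E(g)$. So $\pi$ is constant on $\overline U$.

The complement of $\mathcal C_d$ is connected, by the maximum principle for $G$. Unicoherence of Euclidean space then shows that $\partial U$ is connected. Suppose $\pi^{-1}(\xi)\cap\partial\mathcal C_d$ splits into two disjoint nonempty closed sets. Attaching each interior component in the fiber to the set containing its boundary splits $\pi^{-1}(\xi)$ in the same way. This is impossible. ∎

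## 8. Yoccoz polynomials

Let $f$ be a Yoccoz polynomial, and let $Z$ be as in Fact 4. Let $\gamma$ be the continuous map sending each angle to the landing point of its ray. Call a chord $(a,b)$ a *landing pair* if $\gamma(a)=\gamma(b)$.

**Lemma 8.1.** *If $\gamma(a)\ne\gamma(b)$, then some chord of a horseshoe in $\mathcal H(f)$ crosses $(a,b)$.*

*Proof.* A *wedge* is an ordered landing pair $m=(s,t)$ at an iterated preimage $z$ of $Z$ such that no angle in the open arc $(s,t)$ lands at $z$. Its *quadrants* are the sets
$$U_\varepsilon(m)=\{(s+v,t-w):0<v,w<\varepsilon\}.$$
By Fact 4(a), some wedge crosses $(a,b)$. So it suffices to find a horseshoe of landing pairs in every quadrant of every wedge.

The map $\sigma$ sends wedges to wedges, and each wedge eventually maps to one of finitely many periodic wedges. Near $z$, the polynomial is injective between the two rays of $m$. Therefore a chord in a small quadrant of $m$ is a landing pair whenever its image is.

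Every quadrant of $m$ contains a wedge. To see this, fix $\theta\in(s,t)$. By Fact 4(a), there are iterated preimages $z_j\to z$ of $Z$ on the arc from $z$ to $\gamma(\theta)$, whose rays separate these two points. Take the wedge $(s_j,t_j)$ at $z_j$ containing $\theta$. Then $s<s_j<\theta<t_j<t$. Every limit angle lands at $z$, so $s_j\to s$ and $t_j\to t$.

Write $m\to m'$ if, for every $\varepsilon>0$, there are $\delta>0$ and an affine inverse branch $\psi$ of an iterate of $\sigma$ on $\mathbb T^2$ such that
$$\psi\big(\overline{U_\delta(m')}\big)\subset U_\varepsilon(m)$$
and $\psi$ takes landing pairs in $U_\delta(m')$ to landing pairs. This relation is transitive. By the two preceding paragraphs, every wedge has an arrow to a periodic wedge. So for each $m$ there is a periodic wedge $e$ with $m\to e\to e$.

Let $\psi_0$ be the contracting inverse branch fixing $e$. Take a branch given by $e\to e$ for small $\varepsilon$, and follow it by a high power of $\psi_0$. We obtain a branch $\psi_1$ mapping $\overline{U_\delta(e)}$ into $U_\delta(e)$. Both branches preserve landing pairs in this quadrant, and their fixed points differ in both coordinates.

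Replace them by iterates so that both are branches of the same $\sigma^{-n}$, with $d^n>2$. In a lift to $\mathbb R^2$ they have the form $x\mapsto(x+w_i)/d^n$. Their attractor $H$ is a horseshoe. It consists of limits of landing pairs, hence of landing pairs.

The horseshoes $\psi_0^j\psi_1(H)$ lie in arbitrarily small quadrants of $e$. The relation $m\to e$ carries them into arbitrarily small quadrants of $m$. ∎

**Proof of Theorem A(4).** Suppose $\pi(g)=\pi(f)$. Apply Proposition 4.1 to $g$ with $p=f$. It gives $g'\in I(\Theta)$ with $\mathcal H(\Theta)=\mathcal H(f)$ and $\|g'-f\|\ge\|g-f\|$.

By Lemmas 3.1 and 8.1, the rays of $f$ in each class of $\Theta$ land together. Fact 4(b) gives $g'=f$, and hence $g=f$. This also shows that $f\in\partial\mathcal C_d$. ∎

**Proof of Theorem B.** The point $\pi(f)$ has a basis of connected open neighborhoods in $X_d$. Their preimages are connected and open, because $\pi$ is a monotone map of compact spaces. These preimages shrink to $f$, because its fiber is a single point. The same argument applies to the restriction of $\pi$ to $\partial\mathcal C_d$. ∎

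## References

- [AKLS] A. Avila, J. Kahn, M. Lyubich, W. Shen, *Combinatorial rigidity for unicritical polynomials*, Ann. of Math. 170 (2009).
- [BFH] B. Bielefeld, Y. Fisher, J. Hubbard, *The classification of critically preperiodic polynomials as dynamical systems*, J. Amer. Math. Soc. 5 (1992).
- [BOPT1] A. Blokh, L. Oversteegen, R. Ptacek, V. Timorin, *The combinatorial Mandelbrot set as the quotient of the space of geolaminations*, arXiv:1503.00351.
- [BOPT2] A. Blokh, L. Oversteegen, R. Ptacek, V. Timorin, *Models for spaces of dendritic polynomials*, Trans. Amer. Math. Soc. 372 (2019).
- [BOT] A. Blokh, L. Oversteegen, V. Timorin, *Root laminations of arbitrary degree*, arXiv:2604.23607.
- [BOTW] A. Blokh, L. Oversteegen, V. Timorin, Yimin Wang, *A model of the cubic connectedness locus*, Nonlinearity 38 (2025), 075014.
- [BH] B. Branner, J. Hubbard, *The iteration of cubic polynomials, Part I*, Acta Math. 160 (1988).
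- [DF] R. Dujardin, C. Favre, *Distribution of rational maps with a preperiodic critical point*, Amer. J. Math. 130 (2008).
- [GT] Y. Gao, G. Tiozzo, *The core entropy for polynomials of higher degree*, J. Eur. Math. Soc. 24 (2022).
- [Go] L. Goldberg, *On the multiplier of a repelling fixed point*, Invent. Math. 118 (1994).
- [GM] L. Goldberg, J. Milnor, *Fixed points of polynomial maps, Part II*, Ann. Sci. École Norm. Sup. 26 (1993).
- [He] C. Henriksen, *The combinatorial rigidity conjecture is false for cubic polynomials*, Trans. Amer. Math. Soc. 355 (2003).
- [Hu] J. Hubbard, *Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C. Yoccoz*, in Topological Methods in Modern Mathematics (1993).
- [K1] J. Kiwi, *Rational rays and critical portraits of complex polynomials*, thesis, arXiv:math/9710212.
- [K2] J. Kiwi, *Combinatorial continuity in complex polynomial dynamics*, Proc. London Math. Soc. 91 (2005).
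- [KvS] O. Kozlovski, S. van Strien, *Local connectivity and quasi-conformal rigidity of non-renormalizable polynomials*, Proc. London Math. Soc. 99 (2009).
- [La] P. Lavaurs, *Systèmes dynamiques holomorphes: explosion de points périodiques paraboliques*, thesis, Orsay (1989).
- [Mi] J. Milnor, *Dynamics in One Complex Variable*, third edition, Princeton (2006).
- [Th] W. Thurston, *On the geometry and dynamics of iterated rational maps*, in Complex Dynamics: Families and Friends (2009).
- [W] Yueyang Wang, *Local connectivity of the filled Julia set bundle over the Mandelbrot set*, arXiv:2610.11793.
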